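# Logarithmic variance and Gaussian fluctuations of random surfaces with arbitrary boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height function of a random lozenge or domino tiling of any simply connected region of diameter $n$ has variance $O(\log n)$. The same holds for alternating sign matrices, for uniform Lipschitz functions, and for every periodic convex Lipschitz surface model in two dimensions, with arbitrary boundary values. We also prove an optimal Berry–Esseen bound for these models, and a central limit theorem for the solid-on-solid model throughout its delocalised phase. The proofs rest on a zero-free strip for the Laplace transform of the height and on the method of Eremenko and Fryntov.

## 1. Introduction

### The model

A connected, locally finite graph, possibly with multiple edges, is **$\ell$-filled** ($\ell\ge3$) if every cycle is a mod 2 sum of cycles of length at most $\ell$. For example, $\mathbb Z^d$ is 4-filled.

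Let $G$ be such a graph. Orient its edges and write $\nabla_eh$ for the increment of $h$ along $e$. Let $\Lambda$ be a finite set of vertices whose complement is nonempty and connected. Fix an integer $R\ge1$ and convex, lower semicontinuous potentials $V_e:\mathbb R\to\mathbb R\cup\{\infty\}$ that are infinite outside $[-R,R]$. They need not be even. Convex potentials on $\mathbb Z$ are extended by linear interpolation.

A **Lipschitz surface** is a random function $h$, with values in $\mathbb Z$ or in $\mathbb R$, that takes arbitrary prescribed values off $\Lambda$ and has density proportional to
$$\exp\Big(-\sum_{e\text{ meeting }\Lambda}V_e(\nabla_eh)\Big)$$
with respect to counting or Lebesgue measure. We assume only that the total mass is positive.

The model is **$q$-periodic** if:

- $G$ has vertex set $\mathbb Z^2$ and contains all nearest-neighbour edges;
- every edge has $\ell^1$-length at most $q$;
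- the oriented graph and the potentials are invariant under $q\mathbb Z^2$.

Such a graph is $(q+3)$-filled. Examples include the following, in some cases after subtracting a periodic function from the height and rescaling (cf. [Sh]):

- lozenge and domino tilings of simply connected regions, with uniform or periodic weights;
- the six-vertex model with $\mathbf c\ge\max(\mathbf a,\mathbf b)$, and in particular uniform alternating sign matrices (the two diagonals carry the potentials $|k|\log(\mathbf c/\mathbf a)$ and $|k|\log(\mathbf c/\mathbf b)$ for $|k|\le1$);
- uniform integer-valued $R$-Lipschitz functions;
- uniform real-valued Lipschitz functions, the "hammock" model of [BLL].

### Results

**Theorem 1.** *For a $q$-periodic Lipschitz surface with $\Lambda\subset[-n,n]^2$, $n\ge2$, and for every $x\in\Lambda$ and $y>0$,*
$$\operatorname{Var}h_x\le CR^2\log n,\qquad \mathbb P(|h_x-\mathbb Eh_x|\ge yR)\le2\exp\Big(-c\min\Big\{\frac{y^2}{\log n},\,y\Big\}\Big).$$
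*The constants $C,c>0$ depend only on $q$. In particular, $\max_x|h_x-\mathbb Eh_x|=O(R\log n)$ with probability at least $1-n^{-10}$.*

The order $\log n$ of the variance is attained, for instance by square ice [DHLRR]. Periodicity cannot be dropped: forcing $h$ to be constant on concentric squares produces a random walk with variance of order $n$.

The next theorem needs neither periodicity nor planarity.

**Theorem 2.** *Let $h$ be a Lipschitz surface on an $\ell$-filled graph. Let $X=\sum_{v\in\Lambda}a_v(h_v-\mathbb Eh_v)$, where the $a_v$ are real, $\sum|a_v|\le1$, and $\sigma^2=\operatorname{Var}X>0$. Then $\mathbb Ee^{zX}\ne0$ for $|\operatorname{Im}z|<\pi/(4\ell R)$. Moreover,*
$$\sup_y|\mathbb P(X\le\sigma y)-\Phi(y)|\le \frac{C\ell R}{\sigma},$$
*where $\Phi$ is the standard normal distribution function and $C$ is absolute.*

Thus a height is asymptotically Gaussian whenever its variance diverges with $\ell$ and $R$ fixed. The rate $1/\sigma$ is optimal for integer heights.

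The third theorem concerns unbounded increments.

**Theorem 3.** *Let $V:\mathbb Z\to\mathbb R$ be even, convex and nonconstant, with $\sum_ke^{-V(k)}e^{ik\theta}>0$ for all real $\theta$. Let $h$ be the integer-valued surface on the square lattice with potential $V$, vanishing outside $[-n,n]^2$. Put $\sigma_n^2=\operatorname{Var}h_0$. If $\liminf\sigma_n^2/\log n>0$, then $h_0/\sigma_n$ converges in law to $N(0,1)$.*

The hypothesis on $V$ holds for $\beta|k|^p$ with $1\le p\le2$ and $\beta>0$. Indeed, $e^{-\beta|k|^p}$ is a mixture of Gaussians, and each Gaussian has a positive Fourier series by Poisson summation. It also holds for the dual of the XY model, $V(k)=-\log I_k(\beta)$, whose series is $e^{\beta\cos\theta}$.

For all these potentials, Lammers [La, "Effective temperature gap" and its extension to the Poisson potential] proved that either $\sigma_n$ is bounded or $\sigma_n^2\ge c\log n$ for all large $n$. This gives the following.

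**Corollary.** *For the solid-on-solid model ($p=1$), for all $1\le p\le2$, and for the dual XY model, the central limit theorem holds at every temperature at which the surface is delocalised.*

### Previous results and what is new

*General domains.* The Kenyon–Okounkov conjecture predicts Gaussian free field fluctuations for tilings, so the variance is expected to be logarithmic. The classical general bound is the martingale estimate of Cohn, Elkies and Propp [CEP], which gives fluctuations $O(\sqrt n)$. Aggarwal and Gorin [AG, Proposition 9] improved this to $o(\sqrt n)$ for lozenge tilings of general simply connected domains. That is the best bound I know in this generality. Theorem 1 replaces it by the sharp $O(\sqrt{\log n})$, with no regularity assumption on the boundary.

*Special domains and states.* Much more is known in particular cases.

- For lozenge tilings of certain strips and polygons, Huang [H1] and Aggarwal–Huang [AH] proved concentration within $n^\varepsilon$ of the limit shape. See [H2] for height fluctuations on polygons.
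- Logarithmic variance is known for liquid dimer states [KOS] and for square ice with flat boundary values [DHLRR].
- Free field limits were recently obtained for the balanced plane state of the six-vertex model [DKLM, O1], and for Lipschitz models on the triangular lattice with zero or two-arc boundary data [O2].
- For the hammock model on the square lattice, Miłoś and Peled [MiP] proved a logarithmic lower bound. The upper bounds of [MaP, Da] do not cover this potential.

These results do not treat arbitrary domains with arbitrary boundary values. Theorem 1 does, uniformly in the potentials.

*Central limit theorems.* Wu [Wu] proved one for square ice with zero boundary values, and posed the problem for generalised solid-on-solid models. The quadratic potential has a Gaussian scaling limit at high temperature [BPR] and throughout its rough phase [O3]. Theorem 2 extends Wu's one-point theorem to all convex Lipschitz potentials and all boundary values, with the optimal rate. The Corollary answers his question for $1\le p<2$ and for the dual XY model.

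We do not prove lower bounds on the variance, compare the mean with the limit shape, or prove convergence to the free field.

### Method

Eremenko and Fryntov [EF], extending work of Michelen and Sahasrabudhe [MS], showed that a zero-free strip makes the modulus of a characteristic function monotone. Its logarithmic derivative is then a harmonic function of one sign, so the variance controls all higher cumulants.

We prove that random surfaces have such a strip. It follows that the characteristic function at a *fixed* frequency is exponentially small in the variance. This forces the covariance function to be almost affine at its intermediate values, which is impossible if the variance is much larger than $\log n$.

The two-copy construction is a form of Sheffield's cluster swapping [Sh]. Reflections of clusters are classical; see [Ai] and the account in [CP]. The parity argument in Lemma 5 is Timár's [Ti].

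## 2. The Eremenko–Fryntov argument

**Lemma 4.** *Let $X$ have mean zero, variance $\sigma^2$, and entire Laplace transform $F(z)=\mathbb Ee^{zX}$.*

*(a) If $X$ is bounded and $F$ has no zeros in $|\operatorname{Im}z|<2\delta$, then $\theta\mapsto|F(t+i\theta)|$ is nonincreasing on $[0,\delta)$ for every real $t$.*

*(b) Whenever this monotonicity holds,*
$$\Big|\log F(z)-\frac{\sigma^2z^2}2\Big|\le\frac{\sigma^2|z|^3}{\delta-|z|}\qquad(|z|<\delta).$$

*Proof.* (a) Suppose $|X|\le B$. The function $u=\log|F|$ is harmonic in the strip, with $u(t+i\theta)\le u(t)$ and $|u(t)|\le B|t|$. Fix $0<b<\delta$. Apply Harnack's inequality to $B(|t|+1)-u$ on the rectangle $|\operatorname{Re}z-t|<1$, $|\operatorname{Im}z|<2\delta$. It gives $u(t+i\theta)=O(1+|t|)$ for $0\le\theta\le2b$.

The function $u(t+i(2b-\theta))-u(t+i\theta)$ is harmonic for $0\le\theta\le b$. It is nonpositive at $\theta=0$ and zero at $\theta=b$. By Phragmén–Lindelöf it is nonpositive throughout. Hence $\partial_\theta u(t+ib)\le0$.

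(b) A zero in $|\operatorname{Im}z|<\delta$ would force $F$ to vanish on a segment, so there is none. Write $\psi=F'/F=\sum_{k\ge1}b_kz^k$. The $b_k$ are real and $b_1=\sigma^2$. In the upper half-disc, $\operatorname{Im}\psi=-\partial_\theta\log|F|\ge0$. Since $|\sin k\varphi|\le k\sin\varphi$ on $[0,\pi]$, for $\rho<\delta$ we obtain Rogosinski's bound
$$|b_k|\rho^k=\Big|\frac2\pi\int_0^\pi\operatorname{Im}\psi(\rho e^{i\varphi})\sin k\varphi\,d\varphi\Big|\le kb_1\rho.$$
Thus $|b_k|\le k\sigma^2\delta^{1-k}$. Now sum the series $\log F=\sum b_kz^{k+1}/(k+1)$. ∎

## 3. The difference of two surfaces

### Reduction to uniform fields

Let $h,h'$ be independent surfaces on the same set, with the same potentials but possibly different boundary values. Put
$$s=h+h',\qquad g=h-h'.$$
Given $s$, each free value $g_v$ ranges over $\mathbb R$, or over $s_v+2\mathbb Z$ in the integer case. The conditional density of $g$ is proportional to $\prod_ew_e(\nabla_eg)$, where
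$$w_e(y)=\exp\Big(-V_e\Big(\frac{\nabla_es+y}2\Big)-V_e\Big(\frac{\nabla_es-y}2\Big)\Big).$$
The function $w_e$ is even and vanishes for $|y|>2R$. By convexity it is nonincreasing in $|y|$.

Given $h,h'$, choose independent variables $\zeta_e$ uniform on $(0,w_e(\nabla_eg)]$. Put
$$r_e=\max\{y\ge0:w_e(y)\ge\zeta_e\}\le2R.$$
Given $s$, the joint density of $(g,\zeta)$ is constant on its support. Therefore
$$\text{given }(s,r),\quad g\text{ is uniform on }\{|\nabla_eg|\le r_e\text{ for all }e\}.\tag{1}$$

Contracting a connected vertex set to a point and deleting loops preserves the property of being $\ell$-filled. Indeed, every cycle of the quotient lifts to a cycle, and the image of a cycle is an edge-disjoint union of cycles of no greater length. Contracting the complement of the domain in (1) thus produces an object of the following kind.

**Definition.** Let $H$ be a finite $\ell$-filled graph with root $o$, equipped with these data:

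- a number $r_e\in[0,2R]$ for each edge;
- a boundary value $\gamma_e\in[-M,M]$ for each edge at $o$, serving as the value of $g$ at the root end of that edge;
- a range for each $v\ne o$, which is either $\mathbb R$ for all $v$, or a coset of $2\mathbb Z$ in $\mathbb Z$ for each $v$.

A **uniform field** is a uniformly chosen $g$ with these ranges and with $|\nabla_eg|\le r_e$ for all $e$. This set is assumed to have positive measure. As a vertex value, we put $g_o=0$. The field is **symmetric** if all $\gamma_e=0$. In that case $g$ and $-g$ have the same law.

### The mirror decomposition

For an edge $e$ with end values $g_u,g_v$, define
$$I_e=\{m\in\mathbb R:|g_u+g_v-2m|\le r_e\}.\tag{2}$$
This interval has length $r_e$ and contains both end values. It consists of the levels in which one end can be reflected without violating the constraint on $e$.

Fix an integer $K>\max(M+2R,\ell R)$. Call $e$ *open* if $I_e\subset(-K,K)$, and let $D=D_K$ be the open cluster of the root. Then $|g|<K$ on $D$. All edges at the root are open.

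**Lemma 5.** *Each component $U$ of $H\setminus D$ has a unique label $m_U\in\{-K,K\}$ that belongs to $I_e$ for every edge $e$ leaving $U$. Let $\mathcal F$ be generated by $D$, $g|_D$ and the labels. Given $\mathcal F$, the fields $(g-m_U)|_U$ are independent symmetric uniform fields on the contracted graphs $H/U^c$.*

*Proof.* An edge leaving $U$ ends in $D$ and is not open. Its interval meets $(-K,K)$ and has length less than $2K$. It therefore contains exactly one of $\pm K$, which we call the label of the edge.

Suppose both labels occur among the edges leaving $U$. The set $U^c$ is connected, since $D$ is connected and every other component is adjacent to $D$. So some cycle crosses the boundary of $U$ exactly twice, once with each label. Write it as a mod 2 sum of cycles of length at most $\ell$. One of these contains an odd number of boundary edges labelled $K$. It crosses the boundary an even number of times, so it also contains an edge labelled $-K$.

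Consecutive intervals along this cycle intersect, except possibly at the root. Their union is therefore an interval of length at most $2\ell R<2K$. It cannot contain both $K$ and $-K$, a contradiction.

Now fix $D$, $g|_D$ and the labels. The remaining conditions on $g$ are the original constraints inside each $U$, together with
$$|g_u-g_v|\le r_e,\qquad|g_u+g_v-2m_U|\le r_e$$
for each edge $e=uv$ with $u\in D$ and $v\in U$. These two inequalities are equivalent to
$$|g_v-m_U|\le r_e-|g_u-m_U|.$$
The conditions thus factor over the components, and each factor defines a symmetric uniform field. ∎

**Lemma 6.** *(a) If $g$ is a symmetric uniform field, $\sum|a_v|\le1$, and $|\theta|<\pi/(4\ell R)$, then $\mathbb Ee^{i\theta\sum a_vg_v}>0$.*

*(b) Let $g$ be any uniform field, with $K$ and $\mathcal F$ as above. For every edge $e=uv$,*
$$\mathbb E\big|\mathbb E[\nabla_eg\mid\mathcal F]\big|\le3R\Big(\mathbb E\cos\frac{\pi g_u}{4K}+\mathbb E\cos\frac{\pi g_v}{4K}\Big).$$

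*Proof.* (a) The expectation is real by symmetry. We induct on the number of vertices, the case of one vertex being trivial. Apply Lemma 5 with $K=2\ell R$, and put
$$Y=\sum_{v\in D}a_vg_v+\sum_Um_U\sum_{v\in U}a_v.$$
Then $|Y|\le K$, and
$$\mathbb Ee^{i\theta\sum a_vg_v}=\mathbb E\Big[\cos(\theta Y)\prod_U\mathbb E\big[e^{i\theta\sum_{v\in U}a_v(g_v-m_U)}\,\big|\,\mathcal F\big]\Big].$$
Each $H/U^c$ has fewer vertices than $H$, because $D$ contains the neighbours of the root. The factors in the product are therefore positive by induction. The cosine is positive because $|\theta Y|<\pi/2$.

(b) Apply Lemma 5 with $2K$ in place of $K$. If $u\notin D_{2K}$, then $g_u$ is conditionally symmetric about $2K$ or $-2K$, so $\cos(\pi g_u/4K)$ has conditional mean zero. The cosine is positive if $u\in D_{2K}$, and is at least $1/\sqrt2$ if $u\in D_K\subset D_{2K}$. Hence
$$\mathbb P(u\in D_K)\le\sqrt2\;\mathbb E\cos\frac{\pi g_u}{4K}.$$
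If neither $u$ nor $v$ lies in $D_K$, they belong to the same component, and $\mathbb E[\nabla_eg\mid\mathcal F]=0$. Otherwise use $|\nabla_eg|\le2R$. ∎

## 4. Proof of Theorem 2

Take two independent copies with the same boundary values. Given $(s,r)$, their difference is a symmetric uniform field on $G/\Lambda^c$. By Lemma 6(a), for real $t$ and $|\theta|<\pi/(4\ell R)$,
$$\big|\mathbb Ee^{(t+i\theta)\sum a_vh_v}\big|^2=\mathbb E\Big[e^{t\sum a_vs_v}\;\mathbb E\big[e^{i\theta\sum a_vg_v}\mid s,r\big]\Big]>0.$$
This is the zero-free strip. Lemma 4, with $\delta=\pi/(8\ell R)$, gives
$$\Big|\log\mathbb Ee^{zX}-\frac{\sigma^2z^2}2\Big|\le\frac{5\sigma^2|z|^3}{4\delta}\le\frac{\sigma^2|z|^2}4\qquad(|z|\le\delta/5).\tag{3}$$
Using $|e^w-1|\le|w|e^{|w|}$, we obtain
$$\big|\mathbb Ee^{i\theta X}-e^{-\sigma^2\theta^2/2}\big|\le\frac{5\sigma^2|\theta|^3}{4\delta}e^{-\sigma^2\theta^2/4}\qquad(|\theta|\le\delta/5).$$
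Esseen's smoothing inequality [Fe, XVI.3] bounds the Kolmogorov distance by
$$\frac1\pi\int_{-\delta/5}^{\delta/5}\frac{|\mathbb Ee^{i\theta X}-e^{-\sigma^2\theta^2/2}|}{|\theta|}\,d\theta+\frac C{\sigma\delta}\le\frac{C'}{\sigma\delta}.\qquad∎$$

## 5. Proof of Theorem 1

In this section $\ell=q+3$, constants depend only on $q$, and lattice distances are $\ell^1$-distances. Put
$$d(u,v)=\sqrt{\operatorname{Var}(h_u-h_v)},\qquad d(u)=\sqrt{\operatorname{Var}h_u}.$$
A nearest-neighbour increment is either deterministic or bounded by $R$. So $d(u,v)$ and $d(u)$ change by at most $R$ when a point moves one step. Also $d(u)\le R\operatorname{dist}(u,\Lambda^c)$ and $|h_u-\mathbb Eh_u|\le CRn$.

Fix $K=20\ell R$ and $\theta_0=\pi/(4K)=\delta/10$. Apply (3) at $z=2i\theta_0$ to the centred versions of $(h_u-h_v)/2$ and $h_u/2$. This gives
$$\big|\mathbb Ee^{i\theta_0(h_u-h_v)}\big|\le e^{-c\,d(u,v)^2/R^2},\qquad\big|\mathbb Ee^{i\theta_0h_u}\big|\le e^{-c\,d(u)^2/R^2}.\tag{4}$$

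Let $\mathcal T=\{(\pm q,0),(0,\pm q)\}$.

**Lemma 7.** *Let $e,e'$ be nearest-neighbour edges, with endpoints $u\in e$ and $y\in e'$. Let $x\in\Lambda$ and $\tau\in\mathcal T$. Then*
$$|\operatorname{Cov}(\nabla_{e'}h,\nabla_eh)|\le CR^2\exp(-c\,d(u,y)^2/R^2),\tag{5}$$
$$|\operatorname{Cov}(h_{x+\tau},\nabla_{e+\tau}h)-\operatorname{Cov}(h_x,\nabla_eh)|\le CR^2n\exp(-c\,d(u)^2/R^2).\tag{6}$$

*Proof of (5).* We may assume that both edges meet $\Lambda$. For two independent copies with the same boundary values, the covariance equals $\frac12\mathbb E[\nabla_{e'}g\,\nabla_eg]$.

Condition on $(s,r)$. The constraints on $G/\Lambda^c$ involve only differences. Hence $g-g_y$ is a symmetric uniform field on that graph, rooted at the image of $y$. For this field $\nabla_{e'}g$ is $\mathcal F$-measurable, because $e'$ is an edge at the root. It is also bounded by $2R$. Apply Lemma 6(b) and average over $(s,r)$:
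$$|\operatorname{Cov}(\nabla_{e'}h,\nabla_eh)|\le3R^2\sum_{v\in e}\mathbb E\cos\big(\theta_0(g_v-g_y)\big)=3R^2\sum_{v\in e}\big|\mathbb Ee^{i\theta_0(h_v-h_y)}\big|^2.$$
Now use (4) and $d(v,y)\ge d(u,y)-R$.

*Proof of (6).* Let $W=\{v:\operatorname{dist}(v,\Lambda^c)>2q\}$. Its complement is connected. If an endpoint of $e$ lies outside $W$, then $d(u)\le(2q+1)R$ and (6) is trivial. So assume that both endpoints lie in $W$.

Let $\tilde h$ be an independent copy of $h$. Put $h'_v=\tilde h_{v+\tau}$, $s=h+h'$ and $g=h-h'$. By independence, the left side of (6) equals $|\operatorname{Cov}(s_x,\nabla_eg)|$.

Condition on $h$ and $h'$ off $W$. Both $W$ and $W+\tau$ lie in $\Lambda$. By periodicity, $h$ and $h'$ are now independent surfaces on $W$ with the same potentials. If $v\notin W$ is adjacent to $W$ in $G$, then $q<\operatorname{dist}(v,\Lambda^c)\le2q$, so
$$|g_v|\le|h_v-\tilde h_v|+|\tilde h_v-\tilde h_{v+\tau}|\le4qR+qR.$$

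Condition also on $s$ and on the variables $r$ of Section 3, constructed on $W$. Then $g$ is a uniform field on $G/W^c$ with $M=5qR$, and our $K$ is admissible. The variable $s_x$ is fixed by this conditioning, and $|s_x-\mathbb Es_x|\le CRn$. Apply Lemma 6(b) and average:
$$|\operatorname{Cov}(s_x,\nabla_eg)|\le CR^2n\sum_{v\in e}\mathbb E\cos(\theta_0g_v)\le CR^2n\sum_{v\in e}\big|\mathbb Ee^{i\theta_0h_v}\big|.$$
The last step uses the independence of $h$ and $h'$. Now use (4). ∎

We now prove the theorem. Fix $x\in\Lambda$ and put $\sigma=d(x)$. We may assume $\sigma\ge8qR$. Define
$$f(u)=\operatorname{Cov}(h_x,h_u),\qquad\mathcal M=\{u:|f(u)-\sigma^2/2|\le\sigma^2/4\}.$$
Then $f(x)=\sigma^2$, $f=0$ off $\Lambda$, and $f$ changes by at most $\sigma R$ in one step. In particular $\mathcal M\subset\Lambda$.

**Step 1: $f$ is almost affine on $\mathcal M$.** For $u\in\mathcal M$, Cauchy–Schwarz gives
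$$\sigma d(u)\ge f(u)\ge\sigma^2/4,\qquad\sigma d(x,u)\ge\sigma^2-f(u)\ge\sigma^2/4.$$
So both $d(u)$ and $d(x,u)$ are at least $\sigma/4$.

Write $\partial_\tau f(u)=f(u+\tau)-f(u)$, and likewise for $h$. For $\tau,\tau'\in\mathcal T$,
$$\begin{aligned}\partial_\tau\partial_{\tau'}f(u)={}&\big[\operatorname{Cov}(h_{x+\tau},\partial_{\tau'}h_{u+\tau})-\operatorname{Cov}(h_x,\partial_{\tau'}h_u)\big]\\&-\operatorname{Cov}(\partial_\tau h_x,\partial_{\tau'}h_{u+\tau}).\end{aligned}$$
Expand each increment of $h$ into $q$ nearest-neighbour increments. Apply (6) to the bracket and (5) to the last term. This yields
$$|\partial_\tau\partial_{\tau'}f(u)|\le\eta:=CR^2n\,e^{-c\sigma^2/R^2}\qquad(u\in\mathcal M).\tag{7}$$

**Step 2: following a level line of $f$.** On a lattice path from $x$ to $\Lambda^c$, choose $u_0$ with $|f(u_0)-\sigma^2/2|\le\sigma R$. Then $u_0\in\mathcal M$. Taking $\tau'=-\tau$ in (7) gives $|\partial_\tau f(u_0)+\partial_{-\tau}f(u_0)|\le\eta$. We can therefore choose a horizontal $\tau_1\in\mathcal T$ and a vertical $\tau_2\in\mathcal T$ with
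$$\partial_{\tau_1}f(u_0)\ge-\eta,\qquad\partial_{\tau_2}f(u_0)\le\eta.$$
Define a walk by
$$u_{j+1}=\begin{cases}u_j+\tau_1&\text{if }f(u_j)\le\sigma^2/2,\\u_j+\tau_2&\text{otherwise.}\end{cases}$$
Let $k$ be the first index with $u_k\notin\mathcal M$. Both coordinates of the walk are monotone and $\mathcal M\subset[-n,n]^2$, so $k\le5n$.

For $j<k$, (7) gives $\partial_{\tau_1}f(u_j)\ge-(j+1)\eta$ and $\partial_{\tau_2}f(u_j)\le(j+1)\eta$. Thus $y_j=|f(u_j)-\sigma^2/2|$ satisfies
$$y_{j+1}\le\max\{y_j+(j+1)\eta,\;q\sigma R\}.$$
Consequently
$$\frac{\sigma^2}4<y_k\le q\sigma R+k^2\eta\le\frac{\sigma^2}8+CR^2n^3e^{-c\sigma^2/R^2}.$$
Since $\sigma\ge R$, this implies $e^{c\sigma^2/R^2}\le Cn^3$. Hence $\sigma^2\le CR^2\log n$.

**Step 3: tails.** By (3), $\mathbb Ee^{t(h_x-\mathbb Eh_x)}\le e^{CR^2t^2\log n}$ for $|t|\le\delta/5$. Chernoff's inequality gives the tail bound. A union bound gives the statement about the maximum. ∎

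## 6. Proof of Theorem 3

We show that every subsequential limit has the monotonicity required in Lemma 4(b), for every $\delta$. Constants may depend on $V$ and on the lower bound for $\sigma_n^2/\log n$. Write $\Lambda=[-n,n]^2\cap\mathbb Z^2$, and let $E$ be the set of edges meeting $\Lambda$.

### Two estimates

There are constants $A,c_0>0$ such that
$$\mathbb E\exp\Big(\sum_eJ_e\nabla_eh\Big)\le\exp\Big(A\sum_eJ_e^2\Big)\qquad\text{if all }|J_e|\le c_0.\tag{8}$$
This follows from the complex translation method of McBryan and Spencer [McS]. The function $\omega(\theta)=\sum_ke^{-V(k)+ik\theta}$ is periodic, analytic in a strip, and positive on $\mathbb R$. In the expansion of $\log\omega(\theta-iJ)$ in $J$, the linear term is imaginary. Hence $|\omega(\theta-iJ)|\le\omega(\theta)e^{AJ^2}$ for small real $J$.

The possible gradients form a subgroup of $\mathbb Z^E$. Let $\nu$ be Haar measure on its annihilator. By orthogonality of characters, the left side of (8) equals
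$$\frac{\int\prod_e\omega(\theta_e-iJ_e)\,d\nu}{\int\prod_e\omega(\theta_e)\,d\nu},$$
and (8) follows.

Take two independent copies, and define $s,g,r_e,I_e$ as in Section 3. Statement (1) still holds, although the $r_e$ are now unbounded. For $e\notin E$ put $r_e=0$ and $I_e=\{0\}$. For any $N$ distinct edges and any $y\ge0$,
$$\mathbb P(r_e\ge y\text{ for each of them})\le(Ce^{-cy})^N.\tag{9}$$

To see this, put $b_e=|\nabla_eh|+|\nabla_eh'|$, which bounds both $|\nabla_es|$ and $|\nabla_eg|$. The function $-\log w_e$ is nondecreasing on $[0,\infty)$ and has slope at least $c$ beyond $b_e+C$. Thus, given $h,h'$, the $r_e$ are independent and
$$\mathbb P(r_e\ge b_e+C+y\mid h,h')\le e^{-cy}.$$
Summing (8) over signs gives $\mathbb Ee^{\lambda\sum b_e}\le C^N$ for a small fixed $\lambda>0$. Hence $\mathbb Ee^{\lambda\sum r_e}\le C^N$, which proves (9).

### Mirrors rarely touch

Let $m\ne0$ be an integer. An **$m$-mirror** is a finite connected set $U\ni0$, with connected complement, such that $m\in I_e$ for every edge leaving $U$. Necessarily $U\subset\Lambda$, and the boundary of $U$ is a simple dual circuit around $0$.

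If $m$-mirrors exist, their union with its holes filled is the largest one. Call it $U_m$. For an integer $K\ge1$, let $T_K$ be the event that $U_K$ and $U_{-K}$ both exist and their boundary circuits pass through a common face.

**Lemma 8.** *If $K\ge\varepsilon\sqrt{\log n}$ for a fixed $\varepsilon>0$, then $\mathbb P(T_K)\to0$ as $n\to\infty$.*

*Proof.* The intervals of the four sides of a common face cover $[-K,K]$, so some side has $r_e\ge K/2$. By (9), faces within $\ell^\infty$-distance $K^2$ of the origin contribute at most $CK^4e^{-cK}$.

Fix a more distant face. For integers $j\in[K^{5/4},K^{3/2}]$, let $\Gamma_j$ be the square lattice circuit of radius $j-\frac12$ about its centre. These circuits are disjoint, and $\Gamma_j$ has at most $8j$ edges. Call $j$ *bad* if some edge of $\Gamma_j$ has $r_e\ge K/2$. By (9), the probability of at least $K^{5/4}$ bad indices is at most
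$$(CK^3e^{-cK})^{\lceil K^{5/4}\rceil}\le\exp(-c'K^{9/4}).$$

Suppose there are fewer bad indices, and both mirror circuits visit the face. Both surround the origin, so both cross every $\Gamma_j$. If $j$ is not bad, the oscillation of $g$ on $\Gamma_j$ is therefore at least $K$. Put
$$Z(h)=\sum_j\frac Kj\operatorname{osc}_{\Gamma_j}h.$$
We have $\sum_j1/j=\frac14\log K+O(1)$, and bad indices contribute at most $1$ to this sum. So for large $K$, either $Z(h)$ or $Z(h')$ is at least $\frac1{10}K^2\log K$.

Choose an ordered pair of vertices on each $\Gamma_j$. There are $\exp(O(K^{3/2}\log K))$ choices. For each choice, write each height difference as a sum of increments along an arc of $\Gamma_j$. Apply (8) with $|J_e|=\lambda K/j$ on that arc, where $\lambda=1/(60A)$. This is allowed for large $K$, because $K/j\le K^{-1/4}$. Summing over the choices gives
$$\mathbb Ee^{\lambda Z(h)}\le\exp\Big(O(K^{3/2}\log K)+8A\lambda^2K^2\sum_j\frac1j\Big)\le\exp(3A\lambda^2K^2\log K).$$
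By Markov's inequality,
$$\mathbb P\big(Z(h)\ge\tfrac1{10}K^2\log K\big)\le\exp\big(-\tfrac\lambda{20}K^2\log K\big).$$
Summing over the $O(n^2)$ possible faces,
$$\mathbb P(T_K)\le CK^4e^{-cK}+Cn^2e^{-cK^2\log K}\to0.\qquad∎$$

### A reflection identity

Let $S_K$ be the event that there is neither a $K$-mirror nor a $(-K)$-mirror.

If there is no $K$-mirror, some path from $0$ to $\Lambda^c$ has $K\notin I_e$ on every edge. The union of its intervals is connected and contains $0$, so it lies in $(-\infty,K)$. The same reasoning applies to $-K$. Hence
$$|g_0|<K\text{ on }S_K,\qquad S_K\subset S_{K'}\text{ for }K\le K'.\tag{10}$$

We claim that for every integrable function $Q\ge0$ of $s$,
$$\Big|\mathbb E\Big[Q\cos\frac{\pi g_0}{2K}\Big]-\mathbb E\Big[Q\cos\frac{\pi g_0}{2K};\,S_K\Big]\Big|\le\mathbb E[Q;\,T_K].\tag{11}$$

For $m=\pm K$, let $B_m$ be the event that $U_m$ exists and no $(-m)$-mirror contains $U_m$ together with all its neighbours. Fix $(s,r)$, and on $B_m$ replace $g$ by $2m-g$ inside $U_m$.

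On an edge leaving $U_m$, this exchanges $|g_u-g_v|$ and $|g_u+g_v-2m|$, both of which are at most $r_e$. On every other edge it preserves both quantities. It therefore preserves the constraints, the set $\{e:m\in I_e\}$, and $U_m$. It also preserves $B_m$, since the remaining condition in that event involves only edges with no endpoint in $U_m$.

By (1), this map is a measure-preserving involution of $B_m$. It reverses the sign of $\cos(\pi g_0/2K)$, so
$$\mathbb E\Big[Q\cos\frac{\pi g_0}{2K};\,B_m\Big]=0.$$
Disjoint circuits around $0$ are nested. Thus, off $T_K$, exactly one of $S_K$, $B_K$, $B_{-K}$ occurs. On $T_K$ at most two occur. This proves (11).

### Conclusion

Let $F_n(z)=\mathbb Ee^{zh_0/\sigma_n}$. The unit current flow between $0$ and $\Lambda^c$ expresses $h_0$ as $\sum J_e\nabla_eh$, with $|J_e|\le1$ and $\sum J_e^2\le C\log n$. By (8) and the hypothesis on $\sigma_n$,
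$$|F_n(z)|\le e^{C(\operatorname{Re}z)^2}\qquad(|\operatorname{Re}z|\le c_0\sigma_n).$$
So every subsequence has a further subsequence along which $h_0/\sigma_n$ converges in law and $F_n\to F$ locally uniformly. The limit has mean zero, variance one, and entire Laplace transform $F$.

Fix $t\in\mathbb R$ and $\theta>0$. Put $Q=e^{ts_0/\sigma_n}$ and $K=\lceil\pi\sigma_n/(2\theta)\rceil$. Then $\mathbb EQ^2$ stays bounded, so $\mathbb E[Q;T_K]\to0$ by Lemma 8 and Cauchy–Schwarz. Also
$$\mathbb E\Big[Q\cos\frac{\pi g_0}{2K}\Big]=\Big|F_n\Big(t+\frac{i\pi\sigma_n}{2K}\Big)\Big|^2.$$
By (11), along the subsequence,
$$|F(t+i\theta)|^2=\lim\mathbb E\Big[Q\cos\frac{\pi g_0}{2K};\,S_K\Big].$$
By (10), the expectation on the right is nondecreasing in $K$. Hence $|F(t+i\theta)|$ is nonincreasing in $\theta\ge0$. Lemma 4(b) now applies for every $\delta$, and letting $\delta\to\infty$ gives $F(z)=e^{z^2/2}$. ∎
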